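\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\bP}{\mathbf{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Erd\H{o}s-type bounds for polynomial progressions]{Erd\H{o}s-type bounds for independent polynomial progressions with repeated degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_t\in\ZZ[y]$ be linearly independent polynomials with zero constant terms and distinct leading terms; their degrees may coincide. We show that a subset of $\{1,\dots,N\}$ without the progression
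$$x,\ x+P_1(y),\ \dots,\ x+P_t(y)$$
has size $O_K(N/(\log N)^K)$ for every $K$. In particular, every set of positive integers whose reciprocals have divergent sum contains such a progression. The proof rests on an inverse theorem with polynomial bounds for the associated counting operator, which is an integer counterpart of Peluse's theorem over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

By the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL}, a set of integers of positive density contains the progression
\begin{align}\label{progression}
x,\ x+P_1(y),\ \dots,\ x+P_t(y)
\end{align}
for any distinct nonzero $P_1,\dots,P_t\in\ZZ[y]$ vanishing at $0$. Here and below, we require the $t+1$ terms to be distinct. Over $\FF_p$, Peluse \cite{Pel19} obtained a power saving when the polynomials are linearly independent, and Kuca \cite{Kuca} obtained bounds of the same shape as in Szemer\'edi's theorem for a family of dependent ones. Much less is known in the integers. A natural target there is the threshold in Erd\H{o}s's conjecture on arithmetic progressions: does divergence of $\sum_{a\in A}1/a$ force $A$ to contain \eqref{progression}?

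Call $P_1,\dots,P_t\in\ZZ[y]$ \emph{separated} if they have zero constant terms, are linearly independent, and no two of them have the same leading term. Polynomials of equal degree are allowed as long as their leading coefficients differ. For example, $y^2,\ 2y^2+y$ is separated. For $d\geqslant t$, so is every $t$-tuple of polynomials of degree $d$ vanishing at $0$ whose coefficients lie outside a certain hypersurface. We answer the question for all separated families.

\begin{theorem}\label{erdos}
Let $P_1,\dots,P_t$ be separated. If $A\subset\NN$ satisfies $\sum_{a\in A}1/a=\infty$, then $A$ contains the progression \eqref{progression}.
\end{theorem}

This follows from a bound saving an arbitrary power of the logarithm, which is our main result.

\begin{theorem}\label{main}
Let $P_1,\dots,P_t$ be separated and $K>0$. If $A\subset[N]$ lacks the progression \eqref{progression}, then
$$|A|\ll \frac{N}{(\log N)^K},$$
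where the implied constant depends on $K$ and the polynomials.
\end{theorem}

For separated families, the theorem of Tao and Ziegler on polynomial progressions in the primes \cite{TZ} is therefore a consequence of the size of the set of primes alone. It also holds for subsets of the primes of relative density $(\log N)^{-K}$.

We deduce Theorem \ref{main} from a counting theorem. Set $P_0=0$, and for periodic $f_0,\dots,f_t:\ZZ\to\CC$ let
$$\Lambda_{q,M}(f_0,\dots,f_t):=\EE_x\EE_{n\in[M]}\prod_{j=0}^t f_j(x+P_j(qn)),$$
where $\EE_x$ is the mean over a period. We write $\Lambda_{q,M}(f)$ when all the functions equal $f$.

\begin{theorem}[Counting theorem]\label{counting}
Let $P_1,\dots,P_t$ be separated. There are $B\in\NN$, $C_0\geqslant B$ and $0<c_0\leqslant 1/4$, depending only on the polynomials, with the following property. Let $\lambda\geqslant1$ and $0<\varepsilon,\eta<1$, let $\delta>0$ be small enough in terms of these and the polynomials, and let $q,M\in\NN$ satisfy $M\geqslant q^{C_0}\exp(\delta^{-3\varepsilon})$. Suppose that a periodic function $f:\ZZ\to[0,1/\delta]$ has average at most $\lambda$ on every arithmetic progression of length $\lfloor M^{c_0}\rfloor$ and step $rq^B$ with $1\leqslant r\leqslant\exp(\delta^{-2\varepsilon})$. Then there is a periodic $F:\ZZ\to[0,\lambda]$ with $\EE F=\EE f$ and
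$$|\Lambda_{q,M}(f)-\Lambda_{q,M}(F)|\leqslant\eta.$$
\end{theorem}

What matters is that $B$ and $c_0$ do not depend on $\lambda$. A set lacking \eqref{progression} thus has a density increment by an arbitrarily large factor on a progression whose length is a fixed power of $N$. Most of the work goes into the following input to Theorem \ref{counting}.

\begin{theorem}[Inverse theorem]\label{inverse}
Let $P_1,\dots,P_t$ be separated. There are $B\in\NN$ and $0<c<1<C$, depending only on the polynomials, with the following property. Let $0<\tau\leqslant1/10$ and $M\geqslant q^C\exp(\log^C(1/\tau))$. If $f_0,\dots,f_t$ are periodic and $1$-bounded and $|\Lambda_{q,M}(f_0,\dots,f_t)|\geqslant\tau$, then for each $j$ there are a positive integer $r\leqslant\tau^{-C}$ and a periodic $1$-bounded function $b$ such that
$$|\EE_x f_j(x)b(x)|\geqslant\tau^C\quad\text{and}\quad |b(x+rq^B)-b(x)|\leqslant M^{-c}\ \text{ for all }x.$$
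\end{theorem}

Linear independence is necessary for Theorem \ref{inverse}, since a linear relation between the terms of \eqref{progression} is detected by additive characters of any order.

Repeated degrees introduce a difficulty which does not arise over finite fields. Consider
\begin{align}\label{example}
x,\ x+y^{2t}+y,\ x+2y^{2t}+y^2,\ \dots,\ x+ty^{2t}+y^t.
\end{align}
At scales between $|y|^t$ and $|y|^{2t}$, this looks like an arithmetic progression of length $t+1$. Its counting operator is therefore sensitive to slowly varying nilsequences of high degree, and one cannot lower the degree of the global Gowers norm which controls it. We deal with this by carrying arbitrary slowly varying weights through the whole degree lowering argument. The base case (Lemma \ref{base}) then has to show that correlations of such weights are orthogonal to all polynomial phases except those close to a rational one with small denominator. The same feature of \eqref{example} limits how far Theorem \ref{main} can be improved.

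\begin{theorem}\label{lower}
For $t\geqslant2$, there is a subset of $[N]$ lacking \eqref{example} of size at least $N\exp(-C(\log N)^{1/\lceil\log_2(t+1)\rceil})$, where $C$ depends on $t$.
\end{theorem}

\subsection{Known results}
For arithmetic progressions, the threshold in Erd\H{o}s's conjecture was passed by Bloom and Sisask \cite{BS} for length three, where Kelley and Meka \cite{KM} later proved quasipolynomial bounds. A recent preprint of OpenAI \cite{OAI1} gives quasipolynomial bounds for every length. We do not use these results.

In the case $t=1$, arbitrary logarithmic savings go back to Pintz, Steiger and Szemer\'edi \cite{PSS88} for square differences. Much stronger bounds are now due to Green and Sawhney \cite{GS} and OpenAI \cite{OAI2}.

For $t\geqslant2$ and linearly independent polynomials, earlier bounds in the integers concern distinct degrees. After the work of Peluse and Prendiville \cite{PP} on $x,x+y,x+y^2$, Peluse \cite{Pel20} proved an inverse theorem and the bound $N(\log\log N)^{-c}$ for all such families. Shao and Wang \cite{SW} improved this to $N(\log N)^{-c}$ with a small $c>0$; see also \cite{KMTT}. We know of no earlier bound of reasonable shape even for $x,x+y^2,x+2y^2+y$. For a fixed measure-preserving system, the qualitative analogue of Theorem \ref{inverse} is due to Frantzikinakis and Kra \cite{FK}.

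Among linearly dependent families, there are bounds for arithmetic progressions with polynomial differences \cite{Pre,PSS,AS} and for $x,x+y,x+2y,x+y^3$ \cite{BGS}. These save less than any power of $\log N$.

\subsection{Notation, terminology, and assumptions}
We fix a separated family and let $d$ be its largest degree. Distinctness of the leading terms is used only through
\begin{align}\label{degrees}
\deg(P_j-P_i)\geqslant\deg P_j\qquad(1\leqslant j\leqslant t,\ 0\leqslant i\leqslant t,\ i\neq j).
\end{align}
The constants $c,C>0$ and all implied constants may depend on the family and change from line to line. We write $[N]=\{1,\dots,N\}$, $[\pm N]=\{-N,\dots,N\}$ and $e(x)=e^{2\pi ix}$. The distance from $x$ to $\ZZ$ is $\|x\|$, and $\C$ is complex conjugation.

Functions of the variables $x,z\in\ZZ$ are always periodic, and $\|f\|_p^p=\EE_x|f(x)|^p$. A \emph{block partition} of step $D$ and length $T$ divides $\ZZ$ into the progressions
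$$\{z\equiv u \bmod D:\ \lfloor z/D\rfloor\in n_0+kT+[T]\}\qquad(u\in[D],\ k\in\ZZ)$$
for some offset $n_0$. Choices made block by block from periodic data are made periodically. A function $f$ is \emph{$(Q,\eta)$-slow} if it is $1$-bounded and $|f(x+Q)-f(x)|\leqslant\eta$ for all $x$. It is then also $(kQ,k\eta)$-slow for $k\in\NN$.

\section{Basic concepts from additive combinatorics}

\subsection{Box norms}
For finitely supported probability measures $\mu_1,\dots,\mu_s$ on $\ZZ$, put
$$[f]_{\mu_1,\dots,\mu_s}:=\EE_x\EE_{h_i^0,h_i^1\sim\mu_i}\prod_{\omega\in\{0,1\}^s}\C^{|\omega|}f(x+h_1^{\omega_1}+\dots+h_s^{\omega_s}).$$
This is the $2^s$-th power of the box norm. A finite set stands for its uniform measure, and $\mu^s$ stands for $s$ copies of $\mu$. The quantity is nonnegative and symmetric in the measures. It is an average of expressions $\EE_x|\EE_{h\sim\mu_1}u(x+h)|^2$, so the Cauchy--Schwarz inequality gives $[f]_{\mu*\nu,\dots}\leqslant[f]_{\nu,\dots}$. For $1$-bounded $f$ we deduce
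\begin{align}\label{monotone}
[f]_{\mu,\mu_2,\dots,\mu_s}\leqslant[f]_{\nu,\mu_2,\dots,\mu_s}+2\|\mu*\nu-\mu\|_{\ell^1}.
\end{align}
This lets us replace a progression by one whose step is a multiple of the old step and whose diameter is much smaller. For $f$ supported on $[N]^m\subset\ZZ^m$ we use the same definition with $N^{-m}\sum_x$ in place of $\EE_x$, and the same remarks apply.

We also use the Gowers--Cauchy--Schwarz inequality. If $h_1,\dots,h_k$ are independent and each $b_i$ is $1$-bounded and does not depend on $h_i$, then
\begin{align}\label{GCS}
\Big|\EE_h\Phi(h)\prod_{i=1}^kb_i(h)\Big|^{2^k}\leqslant\EE_{h^0,h^1}\prod_{\omega\in\{0,1\}^k}\C^{|\omega|}\Phi(h^\omega),
\end{align}
where $h^\omega=(h_1^{\omega_1},\dots,h_k^{\omega_k})$. Polynomial progressions are controlled by box norms, by a theorem of Kravitz, Kuca and Leng.

\begin{lemma}[Theorem 1.6 of \cite{KKL}]\label{KKL}
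Given $d,\ell,m$, there are $s',C$ such that the following holds. Let $\bP_0=0,\bP_1,\dots,\bP_\ell\in\ZZ^m[n]$ have degree at most $d$, coefficients in $[\pm V]^m$ and nonconstant differences. Let $w_{ij}$ and $d_{ij}$ be the leading coefficient and degree of $\bP_j-\bP_i$. Suppose that $C\tau^{-C}\leqslant M\leqslant(N/V)^{1/d}$, that $F_0,\dots,F_\ell$ are $1$-bounded and supported on $[N]^m$, and that
$$\Big|\sum_{v\in\ZZ^m}\EE_{n\in[M]}\prod_{i=0}^\ell F_i(v+\bP_i(n))\Big|\geqslant\tau N^m.$$
Then for each $j$ we have $[F_j]\geqslant\tau^C/C$, where the box norm is taken along $s'$ copies of each of the sets $w_{ij}[\pm M^{d_{ij}}]$, $i\neq j$.
\end{lemma}

\subsection{Nilsequences}\label{nil section}
We follow the conventions of \cite{GT,Leng} on nilmanifolds, Mal'cev bases, complexity and Lipschitz norms. Groups are connected and simply connected, metrics are right-invariant, and $G_{(i)}$ is the lower central series. We say that a nilmanifold $G/\Gamma$ with a $1$-bounded function $F$ on it has \emph{size at most $L\geqslant2$} if its dimension is at most $L$, and its complexity and the Lipschitz norm of $F$ are at most $e^L$.

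\begin{lemma}[Leng--Sah--Sawhney \cite{LSS}]\label{LSS}
Let $s\geqslant2$ and $0<\sigma\leqslant1/10$. If $b$ is $1$-bounded and $\|b\|_{U^s[T]}\geqslant\sigma$, then $|\EE_{n\in[T]}\overline{b(n)}F(g(n)\Gamma)|\geqslant e^{-L}$ for a nilsequence of degree $s-1$ and size at most $L=\log^{O_s(1)}(1/\sigma)$.
\end{lemma}

\begin{lemma}[Leng \cite{Leng}]\label{Leng}
Let $F(g(n)\Gamma)$ be a nilsequence of degree $k$ and size at most $L$, where $G$ has step $s$. Suppose that $F$ has a nonzero $G_{(s)}$-vertical frequency $\xi$ with $|\xi|\leqslant e^L$, that $T\geqslant\exp(L^C)$ for a suitable $C=C(k)$, and that $|\EE_{n\in[T]}F(g(n)\Gamma)|\geqslant e^{-L}$. Then there are at most $L$ horizontal characters $\chi_i:G\to\RR$ of modulus at most $\exp(L^C)$ such that $\|\chi_i\circ g\|_{C^\infty[T]}\leqslant\exp(L^C)$ and $\xi$ vanishes on $G'_{(s)}$, where $G'=\bigcap_i\ker\chi_i$.
\end{lemma}

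We freely use the following standard operations; see Appendix A of \cite{GT}, and the appendices of \cite{Leng} for the dependence on dimension. In bounded degree, each of them replaces $L$ by $L^{O(1)}$. Here ``bounded'' and ``rational'' refer to coordinates of size and height $\exp(L^{O(1)})$.
\begin{itemize}
\item Taking products, rational subgroups, and quotients by rational normal subgroups.
\item Choosing a bounded representative of a point of $G/\Gamma$, and translating $F$ by a bounded element.
\item Approximating $F$ by a sum of functions with vertical frequencies.
\item Passing to a Mal'cev basis adapted to a given rational filtration, starting from any basis which has rational structure constants and in which $h\ZZ^{\dim G}\subset\log\Gamma\subset h^{-1}\ZZ^{\dim G}$ for a bounded integer $h$.
\end{itemize}

\subsection{Counting polynomial progressions in dense sets}
The next lemma is Varnavides's averaging argument; compare \cite{BHMP}.

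\begin{lemma}\label{dense}
For each $\lambda\geqslant1$ there is $c(\lambda)>0$ such that $\Lambda_{q,M}(F)\geqslant c(\lambda)$ for all $q\in\NN$, all $M\geqslant1/c(\lambda)$ and all $F:\ZZ\to[0,\lambda]$ with $\EE F=1/2$.
\end{lemma}
\begin{proof}
The set $E=\{F\geqslant1/4\}$ has density at least $1/(4\lambda)$. Write $P_j(y)=\sum_{i=1}^dc_{ji}y^i$. By the multidimensional polynomial Szemer\'edi theorem \cite{BL} and compactness, there is $n_0=n_0(\lambda)$ such that every subset of $[n_0]^d$ of density at least $1/(8\lambda)$ contains the points $v+(c_{ji}k^i)_{i=1}^d$, $0\leqslant j\leqslant t$, for some $v$ and some $k\in[n_0]$.

Fix $n$. For a proportion at least $1/(8\lambda)$ of $x$, the set of $v\in[n_0]^d$ with $x+\sum_iv_i(qn)^i\in E$ has density at least $1/(8\lambda)$. Hence
$$\sum_{k\in[n_0]}\EE_x\prod_{j=0}^t1_E(x+P_j(qkn))\geqslant\frac1{8\lambda n_0^d}.$$
Sum this over $n\leqslant M/n_0$, noting that each value of $kn$ occurs at most $n_0$ times.
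\end{proof}

\section{Deriving upper bounds in Theorem \ref{main}}

\begin{proof}[Proof of Theorems \ref{erdos} and \ref{main} assuming Theorem \ref{counting}]
We may assume $K\geqslant1$. Put
$$\varepsilon=\frac1{5K},\qquad K_0=\max(B+1,4d/c_0),\qquad\lambda=K_0^{1/\varepsilon},\qquad\delta=(\log N)^{-K}.$$
Suppose that $N$ is large and that $A\subset[N]$ lacks \eqref{progression} and has density at least $\delta$. We construct progressions $x_i+q_i[N_i]$ on which $A$ has density $\alpha_i\geqslant\lambda^i\delta$, with
\begin{align}\label{iteration}
\log q_i\leqslant K_0^i\delta^{-2\varepsilon}\quad\text{and}\quad\log N_i\geqslant K_0^{-i}\log N.
\end{align}
This is absurd for large $i$. We start with $[N]$.

Suppose that the $i$-th progression is given, and write $q=q_i$ and $M=\lfloor N_i^{1/(2d)}\rfloor$. Since $\lambda^i\delta\leqslant1$, we have $K_0^i\leqslant\delta^{-\varepsilon}$. Thus $\log q\leqslant\delta^{-3\varepsilon}$ and $\log N_i\geqslant\delta^{-4\varepsilon}$, and so $M\geqslant q^{C_0}\exp(\delta^{-3\varepsilon})$. Let $A'=\{n\in[N_i]:x_i+qn\in A\}$ and
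$$f(x)=\alpha_i^{-1}1_{A'+2N_i\ZZ}(\lfloor x/q\rfloor).$$
Then $0\leqslant f\leqslant1/\delta$ and $\EE f=1/2$. For $n\in[M]$, the numbers $P_j(qn)/q$ are integers of absolute value less than $N_i$. Any configuration counted by $\Lambda_{q,M}(f)$ therefore comes from a single translate of $A'$, and gives a configuration \eqref{progression} in $A$ with $y=qn$. Two of its terms must coincide, which leaves $O(1)$ values of $n$. Hence $\Lambda_{q,M}(f)\ll\delta^{-t-1}/M$, which is less than $c(\lambda)/2$.

By Lemma \ref{dense}, the conclusion of Theorem \ref{counting} with $\eta=c(\lambda)/2$ fails for $f$. So $f$ has average greater than $\lambda$ on a progression of length $H=\lfloor M^{c_0}\rfloor$ and step $rq^B$, where $r\leqslant\exp(\delta^{-2\varepsilon})$. Along it, $\lfloor x/q\rfloor$ runs through a progression of step $rq^{B-1}$ and diameter less than $N_i$, which meets only one translate $[N_i]+2N_ik$. The intersection is a progression of length at least $\delta H$ on which $A'+2N_ik$ has density at least $\lambda\alpha_i$. This gives the next progression, with $q_{i+1}=rq^B$ and $N_{i+1}\geqslant\delta H\geqslant N_i^{c_0/(4d)}$. It satisfies \eqref{iteration}, and Theorem \ref{main} follows.

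For Theorem \ref{erdos}, take $K=2$. If $A$ lacks \eqref{progression}, then its elements in $(2^{k-1},2^k]$ contribute $O(k^{-2})$ to the sum of reciprocals.
\end{proof}

\section{Proof of Theorem \ref{counting}}

In this section we assume Theorem \ref{inverse}. Applied directly to $f$, it involves moduli up to $\delta^{-C}$, and we cannot afford their least common multiple. We instead show that the part of $f$ seen by these moduli has $L^p$ norm $O(\delta^{-1/p})$. A second application of Theorem \ref{inverse} then involves only moduli up to $\delta^{-\varepsilon}$. The use of global hypercontractivity to handle many moduli at once is due to Green and Sawhney \cite{GS}.

\begin{lemma}\label{Lp}
There is $p_0$, depending only on the polynomials, such that Theorem \ref{inverse} holds, with a larger $C$, if the functions satisfy $\|f_i\|_{p_0}\leqslant1$ instead of being $1$-bounded.
\end{lemma}
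\begin{proof}
Let $C\geqslant2$ be as in Theorem \ref{inverse}, and take $p_0=C(t+2)+1$ and $Z=2(t+1)/\tau$. The truncation $f_i'=f_i1_{|f_i|\leqslant Z}$ satisfies $\|f_i-f_i'\|_u\leqslant Z^{1-p_0/u}$ for $1\leqslant u\leqslant p_0$. H\"older's inequality with $u=t+1$ gives $|\Lambda_{q,M}(f_0',\dots,f_t')|\geqslant\tau/2$. Apply Theorem \ref{inverse} to the functions $f_i'/Z$ with parameter $Z^{-t-2}$. It gives $|\EE f_j'b|\geqslant Z^{1-C(t+2)}$, whereas $\|f_j-f_j'\|_1\leqslant Z^{-C(t+2)}$.
\end{proof}

Let $\Omega=\prod_\ell\Omega_\ell$ be a finite product probability space, and let $E_\ell$ average out the coordinate $\ell$. A function on $\Omega$ has the orthogonal decomposition
$$\Psi=\sum_T\Psi^{=T},\qquad\Psi^{=T}=\prod_{\ell\in T}(1-E_\ell)\prod_{\ell\notin T}E_\ell\,\Psi.$$
Write $\Psi^{\leqslant J}=\sum_{|T|\leqslant J}\Psi^{=T}$. For a set $U$ of coordinates and $y\in\Omega_U$, define a function of the remaining coordinates by $D_{U,y}\Psi=\sum_{T\supset U}\Psi^{=T}(y,\cdot)$. The next lemma is a weak form of the global hypercontractive inequality of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

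\begin{lemma}\label{moment}
If $\Psi=\Psi^{\leqslant J}$ is real and $p$ is even, then $\|\Psi\|_p\ll_{p,J}\max_{U,y}\|D_{U,y}\Psi\|_2$.
\end{lemma}
\begin{proof}
Call the maximum $m$. For independent $x,x'\in\Omega$, let
$$\Delta_T=\sum_{V\subset T}(-1)^{|T\setminus V|}\Psi^{=T}(x_V,x'_{T\setminus V}),\qquad S=\sum_T\Delta_T^2.$$
Then $\Psi(x)=\EE_{x'}\sum_T\Delta_T$. Exchanging $x_\ell$ and $x'_\ell$ changes the sign of $\Delta_T$ if $\ell\in T$ and fixes it otherwise. Jensen's inequality and Bonami's inequality for polynomials in random signs therefore give $\|\Psi\|_p^p\ll\EE S^{p/2}$.

Condition on the pairs $(x_\ell,x'_\ell)$ with $\ell\in U$. Bound $\Delta_T^2$ by $2^J$ times the sum of the squares of its terms, and group these according to $U'=T\cap U$ and $V\cap U$. Since $\sum_{T\supset U'}\|\Psi^{=T}(y,\cdot)\|_2^2=\|D_{U',y}\Psi\|_2^2$, the conditional expectation of $S$ is at most $4^J3^{|U|}m^2$. Now expand $n-1$ of the factors in $S^n$, and in each term condition on the at most $nJ$ coordinates that they involve. This gives $\EE S^n\ll m^2\EE S^{n-1}$ for $n\leqslant p/2$.
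\end{proof}

\begin{proof}[Proof of Theorem \ref{counting}]
Take $B,c,C,p_0$ from Lemma \ref{Lp}, and set $c_0=c/4$ and $C_0=\max(B,C)$. In this proof $c$ and $C$ keep these values, and implied constants may depend on $\lambda,\varepsilon,\eta$. Let
$$H=\lfloor M^{c_0}\rfloor,\qquad w=\delta^{-\varepsilon},\qquad R=\delta^{-(2t+3)C},\qquad J=\lceil(2t+3)C/\varepsilon\rceil,$$
and fix an even $p\geqslant\max(p_0,2C(t+1)/\varepsilon)$. For a prime $\ell\leqslant R$, let $\ell^*$ be its largest power not exceeding $R$. Put
$$W=\prod_{\ell\leqslant w}\ell^*,\qquad\Omega=\prod_{w<\ell\leqslant R}\ZZ/\ell^*\ZZ.$$
Then $WR^J\leqslant\exp(\delta^{-2\varepsilon})$. Every $r\leqslant R$ divides $W|\Omega_V|$ for some set $V$ of at most $J$ coordinates. We call a quantity \emph{negligible} if it is $O(\delta^{-O(1)}/H)$; it is then smaller than any fixed power of $\delta$.

Take a block partition of step $Wq^B$ and length $H^2$. Let $F$ be the function obtained by averaging $f$ over each block. Then $0\leqslant F\leqslant\lambda$ and $\EE F=\EE f$.

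\emph{An intermediate function.} Identify a block with $[H^2]$, and map it to $\Omega$ by reduction. Let $\phi$ be the function on $\Omega$ such that $\langle\phi,\Theta\rangle=\EE_{n\in[H^2]}f(n)\Theta(n)$ for all real $\Theta$. On this block, define $F'(n)=\phi^{\leqslant J}(n)$. We claim that
\begin{align}\label{Lp bound}
\|F'\|_p\ll\delta^{-1/p}.
\end{align}

For $|V|\leqslant J$ and $y\in\Omega_V$, let $\phi_{V,y}=\phi(y,\cdot)$, and let $I_{V,y}\subset[H^2]$ be the corresponding residue class. It has at least $H$ elements, so $f$ has average at most $2\lambda$ on it. In particular, all components of $\phi$ of degree at most $J$ are $O(1)$. Define
$$a_i=\max_{|V|\leqslant J-i,\ y}\|\phi_{V,y}^{\leqslant i}\|_2\qquad(0\leqslant i\leqslant J),$$
so that $a_0\ll1$. Let $\Theta=\phi_{V,y}^{\leqslant i}$ with $|V|\leqslant J-i$. For $1\leqslant|U|\leqslant i$, the function $D_{U,y'}\Theta$ is a signed sum of $2^{|U|}$ averages of functions $\phi_{V\cup U,y''}^{\leqslant i-|U|}$. Lemma \ref{moment} thus gives
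\begin{align}\label{Theta}
\|\Theta\|_p\ll\|\Theta\|_2+\max_{i'<i}a_{i'}.
\end{align}
The function $\Theta^p$ is a sum of $\delta^{-O(1)}$ bounded functions of period at most $R^{pJ}$. Its averages over $I_{V,y}$ and over the product space therefore differ negligibly. By H\"older's inequality and $f\leqslant1/\delta$,
$$\|\Theta\|_2^2=\langle\phi_{V,y},\Theta\rangle\ll\EE_{n\in I_{V,y}}f(n)|\Theta(n)|\ll\delta^{-1/p}(\|\Theta\|_p+1).$$
With \eqref{Theta}, this shows by induction that $a_i\ll\delta^{-1/p}$. Taking $V=\emptyset$ and $i=J$ in \eqref{Theta} and returning to the block proves \eqref{Lp bound}.

\emph{Replacing $f$ by $F'$.} By telescoping, $\Lambda_{q,M}(f)-\Lambda_{q,M}(F')$ is a sum of $t+1$ terms. Each has an entry $f-F'$, and all entries have $L^p$ norm at most $2/\delta$. Suppose that one term has size at least $\delta$. By Lemma \ref{Lp} with $\tau=\delta^{2t+3}$, we have $|\EE(f-F')b|\geqslant1/R$ for an $(rq^B,M^{-c})$-slow function $b$ with $r\leqslant R$.

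Choose $|V|\leqslant J$ such that $r$ divides $W|\Omega_V|$. On each $I_{V,y}$, the function $b$ varies by at most $WH^2M^{-c}$, which is negligible. So on each block $b$ differs negligibly from a $1$-bounded function $b'$ on $\Omega_V$. But
$$\EE_{n\in[H^2]}f(n)b'(n)=\EE_\Omega\phi b'=\EE_\Omega\phi^{\leqslant J}b',$$
and the right-hand side differs negligibly from $\EE_{n\in[H^2]}F'(n)b'(n)$. This is a contradiction. Hence $|\Lambda_{q,M}(f)-\Lambda_{q,M}(F')|\leqslant(t+1)\delta\leqslant\eta/2$.

\emph{Replacing $F'$ by $F$.} Suppose that $|\Lambda_{q,M}(F')-\Lambda_{q,M}(F)|\geqslant\eta/2$. By telescoping and \eqref{Lp bound}, we may apply Lemma \ref{Lp} with $\tau\gg\delta^{(t+1)/p}$. It gives $|\EE(F'-F)b|\geqslant1/w$ for an $(rq^B,M^{-c})$-slow $b$ with $r\leqslant\tau^{-C}\leqslant w$. Now $r$ divides $W$, so $b$ has negligible variation on each block. Since $F'-F$ has negligible average on each block, this is again a contradiction.
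\end{proof}

\section{Proof of Theorem \ref{inverse}}

As in \cite{Pel19,Pel20,Kuca}, we prove a statement about twisted averages by induction on the number of arbitrary functions. A \emph{twist} is a family $(\theta_x)_{x\in\ZZ}$ of real polynomials of degree at most $d$, periodic in $x$. For a progression $Y$ of step $Q$ and length $M$, let
$$\Lambda_Y^\theta(f_0,\dots,f_t):=\EE_x\EE_{y\in Y}\,e(\theta_x(y))\prod_{j=0}^tf_j(x+P_j(y)).$$
All the $f_j$ in this section are $1$-bounded. Constants may depend on a parameter $0<\varepsilon\leqslant1/2$. Our standing assumption is that
\begin{align}\label{standing}
0<\tau\leqslant\tfrac1{10},\qquad Y\subset[-QM/\tau,QM/\tau],\qquad M\geqslant Q^{C_*}\exp(\log^{C_*}(1/\tau)),
\end{align}
where in each statement $C_*$ is chosen after all the other constants.

A \emph{modulus} is a positive integer $rQ^k$ with $r\leqslant\tau^{-O(1)}$ and $k=O(1)$. There are $\tau^{-O(1)}$ moduli. By \eqref{standing}, moduli and quantities of size $\exp(\log^{O(1)}(1/\tau))$ are smaller than any of the powers $M^c$ that occur. Suppose that $Y'\subset Y$ is a progression whose step is a modulus and whose diameter is at least $\tau^{O(1)}QM$. Then $M^{1/2}\leqslant|Y'|\leqslant M$, and $Y'$ satisfies \eqref{standing} with $\tau^{O(1)}$ in place of $\tau$ and with any prescribed constant in place of $C_*$, provided that $C_*$ is large enough. Moduli for $Y'$ are moduli for $Y$.

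For $0\leqslant m<t$, let $\SSS(m)$ be the assertion that the following holds for every $\varepsilon$.
\begin{quote}
Suppose that $f_{m+1},\dots,f_t$ are $(Q,M^{-\varepsilon})$-slow, that $\theta_x=\sum_{j>m}\alpha_j(x)P_j$, and that $|\Lambda_Y^\theta(f_0,\dots,f_t)|\geqslant\tau$. Then there are a modulus $v$ and an $x$ with $f_0(x)\neq0$ such that $\|v\alpha_j(x)\|\leqslant M^{-c}$ for all $j>m$.
\end{quote}
We state the three lemmas needed, deduce Theorem \ref{inverse}, and then prove them.

\begin{lemma}[Box norm control]\label{control}
There are integers $a\geqslant1$, $s\geqslant2$ and a constant $C$ such that the following holds for any $Y$ and any twist. Suppose that $0<\sigma\leqslant1/10$, $M\geqslant\sigma^{-C}$ and $|\Lambda_Y^\theta(f_0,\dots,f_t)|\geqslant\sigma$. Let $D=aQ^d$ and $1\leqslant j\leqslant t$. Then $[f_j]_{(D[T])^s}\geqslant\sigma^C$ for each $T\in\NN$ with $DT\leqslant\sigma^C(QM)^{\deg P_j}$.
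\end{lemma}

\begin{lemma}[Base case]\label{base}
Let $f_1,\dots,f_t$ be $(Q,M^{-\varepsilon})$-slow, let $\theta$ be any twist, and suppose that $|\Lambda_Y^\theta(f_0,\dots,f_t)|\geqslant\tau$. Then there are a modulus $v$ and an $x$ with $f_0(x)\neq0$ such that every nonconstant coefficient of $v\theta_x$ is within $M^{-c}$ of an integer.
\end{lemma}

\begin{lemma}[Degree lowering]\label{lowering}
Let $1\leqslant m\leqslant t$ and assume $\SSS(m-1)$. Suppose that $f_{m+1},\dots,f_t$ are $(Q,M^{-\varepsilon})$-slow, that $\theta_x=\sum_{j>m}\alpha_j(x)P_j$, and that $|\Lambda_Y^\theta(f_0,\dots,f_t)|\geqslant\tau$. Then there are a modulus $Q'$ divisible by $Q$ and a $(Q',M^{-c})$-slow function $b$ such that
$$|\Lambda_Y^\theta(f_0,\dots,f_{m-1},b,f_{m+1},\dots,f_t)|\geqslant\tau^{O(1)}.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{inverse}]
By linear independence, a fixed nonzero integer multiple of each $\alpha_j$ is a fixed integer combination of the nonconstant coefficients of $\sum_i\alpha_iP_i$. So Lemma \ref{base} gives $\SSS(0)$. To pass from $\SSS(m-1)$ to $\SSS(m)$, replace $f_m$ by the function $b$ of Lemma \ref{lowering}. Choose a residue class of $Y$ modulo $Q'$ on which the average is still at least $\tau^{O(1)}$, and apply $\SSS(m-1)$ there with $\alpha_m=0$.

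Thus Lemma \ref{lowering} applies with $m=t$, $\theta=0$ and $Y=q[M]$. The order of $P_1,\dots,P_t$ was arbitrary. So in a count of size $\tau^{O(1)}$ we can replace any one of $f_1,\dots,f_t$ by a function which is $(Q',M^{-c})$-slow for some modulus $Q'$, and the count remains of size $\tau^{O(1)}$.

If every function except $f_j$ is slow in this sense, then so is
$$z\mapsto\EE_{y\in Y}\prod_{i\neq j}f_i(z-P_j(y)+P_i(y)),$$
with the product of the moduli and a smaller $c$. The count is the correlation of $f_j$ with this function. Replacing $f_1,\dots,f_t$ in turn therefore proves the theorem for $j=0$.

Next, write the original count as $\EE f_0\D_0$. The count with $\overline{\D_0}$ in place of $f_0$ is $\|\D_0\|_2^2\geqslant\tau^2$. By the case $j=0$, the function $\D_0$ correlates with a slow function. This says that $f_0$ too can be replaced by a slow function, with the others unchanged. Replacing all the functions except $f_j$ now proves the theorem for any $j$.
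\end{proof}

\subsection{Proof of Lemma \ref{control}}
We lift the average to a progression with fixed coefficients in higher dimension. Let $Y=y_0+Q[M]$ and $P_j(y)=\sum_ic_{ji}y^i$. Take the lattice $\ZZ^m$ with basis vectors $\mathbf e_{il}$ for $1\leqslant l\leqslant i\leqslant d$ and one further vector $\mathbf e_*$. Define $\pi:\ZZ^m\to\ZZ$ by $\pi(\mathbf e_{il})=y_0^{i-l}Q^l$ and $\pi(\mathbf e_*)=0$. The polynomials
$$\bP_j(n)=\sum_{l\leqslant i}c_{ji}\binom il n^l\mathbf e_{il}$$
satisfy $\pi(\bP_j(n))=P_j(y_0+Qn)-P_j(y_0)$.

By the invertibility of the Vandermonde matrix, each $n^i$ with $i\leqslant d$ is a linear combination of the polynomials $(u+ln)^i$, $0\leqslant l\leqslant d$. Hence there are functions $\vartheta_{x,l}$ with $\theta_x(y_0+Qn)=\sum_{l=0}^d\vartheta_{x,l}(u+ln)$ for all $u$ and $n$.

Consider the configuration formed by $\bP_0=0,\bP_1,\dots,\bP_t$ and $ln\mathbf e_*$ for $1\leqslant l\leqslant d$. Let $V=O(1)$ bound its coefficients, and let $N=3VM^d$. For each $x$, attach to $\bP_j$ and to $ln\mathbf e_*$ respectively the functions
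$$F_j^x(v)=f_j(x+\pi(v)+P_j(y_0)),\qquad G_l^x(v)=e(\vartheta_{x+\pi(v),l}(v_*)),$$
where the position $0$ receives $F_0^xG_0^x$. Restrict this last function to the cube $(N/3,2N/3]^m$ and the others to $[N]^m$. The resulting count, divided by $N^m$, has mean $3^{-m}\Lambda_Y^\theta(f_0,\dots,f_t)$ over $x$. It is therefore $\gg\sigma$ in absolute value for a proportion $\gg\sigma$ of $x$. Lemma \ref{KKL} gives
$$\EE_x[F_j^x1_{[N]^m}]_{w_1[\pm M^{e_1}],\dots,w_s[\pm M^{e_s}]}\geqslant\sigma^{C_1}$$
for a constant $C_1$. Each $w_k$ is the leading coefficient of the difference of $\bP_j$ and another member of the configuration, and $e_k$ is the degree of that difference. By \eqref{degrees}, we have $\deg P_j\leqslant e_k\leqslant d$. Also $\pi(w_k)=a_kQ^{e_k}$ for a nonzero integer $a_k$ depending only on the family.

Let $a$ be a positive common multiple of all the $a_k$, for all $j$, and put $w_k'=(D/\pi(w_k))w_k$. Since $DT/|\pi(w_k)|\leqslant\sigma^CM^{e_k}$, inequality \eqref{monotone} lets us replace each $w_k[\pm M^{e_k}]$ by $w_k'[T]$ with an error $O(\sigma^C)$. All shifts now have size $O(\sigma^CN)$. With another error $O(\sigma^C)$ we may drop the cutoff and average the base point over $[N]^m$. As $\pi(w_k')=D$, the average over $x$ is then $[f_j]_{(D[T])^s}$. The lemma follows if $C$ is large enough compared with $C_1$.\qed

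\subsection{Proof of Lemma \ref{lowering}}
The argument follows the degree lowering of Peluse and Prendiville \cite{PP,Pel20}, except that one direction of the box norm is kept short. As a result, we locate frequencies only approximately, and the remaining uncertainty is absorbed into a slow function. Put $e_m=\deg P_m$ and
$$\D=\EE_{y\in Y}G_y,\qquad G_y(z)=e(\theta_{z-P_m(y)}(y))\prod_{j\neq m}f_j(z-P_m(y)+P_j(y)),$$
so that the given average is $\EE f_m\D$. The average with $\overline\D$ in place of $f_m$ is at least $\tau^2$. By Lemma \ref{control}, $[\D]_{\mu^s}\geqslant\tau^{O(1)}$, where $\mu=D[T]$ and $DT\geqslant\tau^{O(1)}(QM)^{e_m}$.

We show by downward induction on $0\leqslant k\leqslant s-1$ that
\begin{align}\label{claim k}
[\D]_{\mu^k,D'[H]}\geqslant\tau^{O(1)}
\end{align}
for some modulus $D'$ divisible by $D$ and some $H=\lfloor M^c\rfloor$ with $0<c\leqslant1/4$. For $k=s-1$ this follows from \eqref{monotone}. For $k=0$ it proves the lemma, with $Q'=D'$ and
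$$b(z)=\EE_{l,l'\in[H]}\overline{\D(z+D'(l-l'))}.$$
So assume \eqref{claim k} with $k+1$ in place of $k$.

\emph{Step 1: choosing frequencies.} By \eqref{monotone}, we can replace one copy of $\mu$ by $D'[T']$, where $D'T'\geqslant\tau^{O(1)}(QM)^{e_m}$ and hence $T'\geqslant M^{1/2}$. Let $\rho$ be the law of the difference of two independent samples of $\mu$, and let $h=(h_1,\dots,h_k)$ have independent coordinates of law $\rho$. Write $u_h=\Delta_{h_1}\cdots\Delta_{h_k}\D$, where $\Delta_nf(z)=f(z+n)\overline{f(z)}$. Averaging over offsets, we find a block partition of step $D'$ and length $T'$ such that
$$\EE_h\EE_I\EE_{l,l'\in[H]}\big|\EE_{z\in I}u_h(z+D'l)\overline{u_h(z+D'l')}\big|^2\geqslant\sigma=\tau^{O(1)},$$
where $I$ runs over the blocks.

Write $I=z_I+D'[T']$, and let $\nu_{I,h}$ be the measure on $\RR/\ZZ$ with density
$$\frac1{T'}\Big|\sum_{n\in[T']}u_h(z_I+D'n)e(-\beta n)\Big|^2.$$
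It has mass at most $1$. Up to $O(H/T')=O(M^{-1/4})$, the average over $l,l'$ above equals
$$\iint|\EE_{l\in[H]}e(l(\beta-\beta'))|^2\,d\nu_{I,h}(\beta)\,d\nu_{I,h}(\beta').$$
Call $(I,h)$ \emph{good} if this integral is at least $\sigma/2$. Good pairs have probability at least $\sigma/4$. The integrand is at most $\sigma/4$ when $\|\beta-\beta'\|>1/(\sigma H)$. So for each good pair there is $\beta(I,h)\in[0,1)$ whose $1/(\sigma H)$-neighbourhood has $\nu_{I,h}$-measure at least $\sigma/4$. Put $\beta(I,h)=0$ for the other pairs. By Plancherel's identity, good pairs satisfy
\begin{align}\label{concentration}
\EE_{z\in I}\big|\EE_{l\in[H']}u_h(z+D'vl)e(-vl\beta(I,h))\big|^2\gg\sigma
\end{align}
for all $v,H'\in\NN$ with $vH'\leqslant\sigma H/100$.

Let $H_1=\lfloor H^{1/2}\rfloor$. For $z=z_I+D'n\in I$, define $\chi_h(z)=0$ if $(I,h)$ is not good, and otherwise
$$\chi_h(z)=\kappa(n)\,\EE_{l,l'\in[H_1]}\overline{u_h(z+D'(l-l'))}\,e((l-l')\beta(I,h)),$$
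where $\kappa(n)=\min(1,(n-1)/H,(T'-n)/H)$. By \eqref{concentration} with $v=1$ and $H'=H_1$,
\begin{align}\label{correlation}
|\EE_h\EE_zu_h(z)\chi_h(z)|\gg\sigma^2.
\end{align}
Moreover, $\chi_h(z)=e(-n\beta(I,h))b_h(z)$, where $b_h$ is $(D',3/H_1)$-slow. Indeed, on a block $b_h$ is $\kappa$ times a moving average of a $1$-bounded function, and it vanishes at both ends of the block.

\emph{Step 2: applying the induction hypothesis.} In \eqref{correlation}, expand the factor $\D(z+h_1+\dots+h_k)$ of $u_h$ as an average over $y$. Each other factor of $u_h$ is independent of some $h_i$. Applying \eqref{GCS} for fixed $z,y$, and then H\"older's inequality, we get
\begin{align}\label{interchange}
\EE_{h^0,h^1}\Big|\EE_z\EE_{y\in Y}\prod_{\omega\in\{0,1\}^k}\C^{|\omega|}\big(G_y(z+h_1^{\omega_1}+\dots+h_k^{\omega_k})\chi_{h^\omega}(z)\big)\Big|\geqslant\sigma_1
\end{align}
with $\sigma_1=\tau^{O(1)}$. For $k=0$ this is just \eqref{correlation}.

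Fix $h^0,h^1$, and put $\beta^\sharp(I)=\sum_\omega(-1)^{|\omega|}\beta(I,h^\omega)$. After substituting $z=x+P_m(y)$, the inner average in \eqref{interchange} is a twisted average whose twist lies in the span of $P_{m+1},\dots,P_t$. Its functions in positions $j>m$ are $(Q,2^kM^{-\varepsilon})$-slow. Its function in position $m$ is
$$e\big(-\beta^\sharp(I)(z-z_I)/D'\big)\,b^\sharp(z)\qquad(z\in I),$$
where $b^\sharp$ is $(D',O(1/H_1))$-slow and vanishes on $I$ unless all the pairs $(I,h^\omega)$ are good.

Call $I$ \emph{major} if $\|v\beta^\sharp(I)\|\leqslant M^{-c_1}$ for some modulus $v$. We claim that, for suitable constants in this definition, the points $z$ outside major blocks contribute at most $\sigma_1/2$ to the inner average.

Suppose otherwise. Split $Y$ into progressions of step $D'$ and diameter comparable to $\tau^CQM$, and choose one of them, $Y'$, on which this contribution is still at least $\sigma_1/2$. On $Y'$, the polynomial $P_m$ is constant modulo $D'$, and by \eqref{standing} it varies by $O(\tau^{C-d}(QM)^{e_m})$. If $C$ is large, then for all $x$ outside a set of density $\sigma_1/4$ the set $x+P_m(Y')$ lies in a single block $I(x)$. Set the function in position $0$ equal to zero at the exceptional $x$ and at those $x$ for which $I(x)$ is major. For the remaining $x$, the phase in position $m$ is a function of $x$ multiplied by $e(\alpha_m(x)P_m(y))$, where $\alpha_m(x)=-\beta^\sharp(I(x))/D'$.

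We have obtained a twisted average over $Y'$ of size at least $\sigma_1/4$. Its twist lies in the span of $P_m,\dots,P_t$, and its functions in positions $m,\dots,t$ are $(D',M^{-c})$-slow. By $\SSS(m-1)$, we have $\|v\alpha_m(x)\|\leqslant M^{-c'}$ for a modulus $v$ and one of the remaining $x$. Then $\|v\beta^\sharp(I(x))\|\leqslant D'M^{-c'}\leqslant M^{-c'/2}$. None of these constants depends on the definition of a major block, so we may use them in that definition. This gives a contradiction and proves the claim.

\emph{Step 3: removing the frequencies.} By \eqref{interchange} and the claim, with probability at least $\sigma_1/2$ over $(I,h^0,h^1)$, the pair $(I,h^1)$ is good and $I$ is major. Fix $h^0$ and the modulus $v$ by the pigeonhole principle, and write $h=h^1$. Every term of $\beta^\sharp(I)$ other than $\pm\beta(I,h)$ is independent of some $h_i$. Hence there are functions $\gamma_i(I,h)$, with $\gamma_i$ independent of $h_i$, such that with probability at least $\tau^{O(1)}$ the pair $(I,h)$ is good and
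$$\Big\|v\Big(\beta(I,h)-\sum_{i=1}^k\gamma_i(I,h)\Big)\Big\|\leqslant M^{-c_1}.$$
Take $H'=\lfloor M^{c_2}\rfloor$ with $c_2>0$ small enough. By \eqref{concentration} and positivity,
$$\EE_h\EE_I\EE_{z\in I}\Big|\EE_{l\in[H']}u_h(z+D'vl)\,e\Big(-vl\sum_i\gamma_i(I,h)\Big)\Big|^2\geqslant\tau^{O(1)}.$$
If $k=0$, this is \eqref{claim k}. Otherwise expand the square, and for fixed $z,l,l'$ apply \eqref{GCS} with
$$\Phi(h)=\D(z+D'vl+h_1+\dots+h_k)\overline{\D(z+D'vl'+h_1+\dots+h_k)}.$$
This gives $[\D]_{\rho^k,D'v[H']}\geqslant\tau^{O(1)}$. Since $\rho$ is the convolution of $\mu$ with a probability measure, \eqref{claim k} follows.\qed

\subsection{Nilsequences with small coefficients}
For Lemma \ref{base}, we shall replace slow functions by slowly moving orbits on nilmanifolds. Along a polynomial, such an orbit moves fast, but its coefficients at the origin remain small. An \emph{$(L,\eta)$-sequence} is a sequence
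$$\psi(n)=F\big(\exp(nX_1+\dots+n^kX_k)\Gamma\big),$$
where $(G/\Gamma,F)$ has size at most $L$ and the elements $X_i$ of the Lie algebra have coordinates at most $\eta$ in absolute value. The number $k$ and the degree of the nilmanifold are $O(1)$, and constants may depend on them. We do not require the polynomial to be adapted to the given filtration. It is always adapted to the filtration $G_i=G_{(\lceil i/k\rceil)}$, which we use when applying Lemma \ref{Leng}.

The first lemma uses the standard lifting of polynomial orbits to linear ones; see Appendix C of \cite{GTZ}.

\begin{lemma}\label{flow}
Let $F(g(n)\Gamma)$ be a nilsequence of bounded degree and size at most $L$. Let $\varphi:[0,1]\to[0,1]$ be $e^L$-Lipschitz with $\varphi(0)=\varphi(1)=0$. Let $p$ be a real polynomial of bounded degree whose nonconstant coefficients have size at most $\eta$. Then $F(g(\lfloor p(n)\rfloor)\Gamma)\varphi(\{p(n)\})$ is an $(L^C,\exp(L^C)\eta)$-sequence.
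\end{lemma}
\begin{proof}
Let $\mathcal G$ be the group of polynomial maps $\RR\to G$ adapted to the filtration $(G_i)$, and let $\mathcal G_\ZZ$ consist of those mapping $\ZZ$ into $\Gamma$. Regard $g$ as an element of $\mathcal G$. Form $\tilde G=\mathcal G\rtimes\RR$ and $\tilde\Gamma=\mathcal G_\ZZ\rtimes\ZZ$ with the law
$$(h,v)(h',v')=(h\cdot h'(\cdot+v),v+v').$$
The group $\tilde G$ is nilpotent of bounded step. Its Lie algebra has a basis consisting of the generator $\partial$ of $\RR$ and the maps $u\mapsto\binom uiX$, where $X$ is a Mal'cev basis vector in $\log G_i$. The structure constants have height $\exp(L^{O(1)})$. By the Baker--Campbell--Hausdorff formula, $\log\tilde\Gamma$ satisfies the last condition in Section \ref{nil section}. So $\tilde G/\tilde\Gamma$ has dimension $O(L)$ and complexity $\exp(L^{O(1)})$.

The function
$$\tilde F((h,v)\tilde\Gamma)=F(h(-\{v\})\Gamma)\varphi(\{v\})$$
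is well defined. It is $\exp(L^{O(1)})$-Lipschitz, as one sees on bounded representatives with $0\leqslant v\leqslant1$, using $\varphi(0)=\varphi(1)=0$. For real $v$,
$$\tilde F(\exp(v\partial)(g,0)\tilde\Gamma)=F(g(\lfloor v\rfloor)\Gamma)\varphi(\{v\}).$$
Choose a bounded representative $g_1$ of $\exp(p(0)\partial)(g,0)\tilde\Gamma$. Our sequence is
$$\tilde F\big(g_1\exp\big((p(n)-p(0))\operatorname{Ad}(g_1^{-1})\partial\big)\tilde\Gamma\big),$$
which has the required form.
\end{proof}

The second lemma is proved by repeatedly reducing the step, a strategy also used in \cite{PSS,AS}. Smallness of the coefficients ensures that no periodic factor appears in the process.

\begin{lemma}\label{small}
Let $\psi$ be an $(L,\eta)$-sequence and let $I\subset[-e^LT,e^LT]$ be an interval of $T$ integers. Suppose that $\min(T,1/\eta)\geqslant\exp(L^C)$ for a suitable $C$.
\begin{enumerate}
\item If $\theta$ is a real polynomial of degree at most $d$ and $|\EE_{n\in I}\psi(n)e(\theta(n))|\geqslant e^{-L}$, then there is a positive integer $r\leqslant\exp(L^C)$ such that the nonconstant coefficients of $r\theta$ are within $\exp(L^C)(\eta+1/T)$ of integers.
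\item If $\zeta:\ZZ\to\CC$ has $|\zeta|\leqslant2$, period at most $e^L$ and mean zero, then $|\EE_{n\in I}\psi(n)\zeta(n)|<e^{-L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $E$ for quantities of size $\exp(L^{O(1)})$, and $\psi(n)=F(g(n)\Gamma)$. We may assume $k\geqslant d$. In case (2), suppose that the correlation is at least $e^{-L}$. We induct on the step $s$ of $G$. If $G$ is trivial, then (1) is Weyl's inequality and (2) is clear.

Let $s\geqslant1$. We may assume that $F$ has a $G_{(s)}$-vertical frequency $\xi$ with $|\xi|\leqslant E$ and that the correlation is at least $1/E$. If $\xi=0$, we pass to $G/G_{(s)}$ and use induction. In case (1) with $s=1$, the sequence $\psi$ is a constant times a polynomial phase with coefficients at most $E\eta$, so Weyl's inequality again applies.

Otherwise we use Lemma \ref{Leng}. In case (1), apply it to $G\times\RR$, the function $F(\cdot)e(\cdot)$ and the sequence $(g,\theta)$ on $I$. In case (2), apply it to $g$ on a residue class in $I$, modulo the period of $\zeta$, on which the average of $\psi$ is at least $1/E$. We obtain horizontal characters $\chi_i$ of $G$ and integers $m_i$, all of size at most $E$, with $m_i=0$ in case (2). The polynomials $\chi_i\circ g+m_i\theta$ have smoothness norm at most $E$ on the progression used. This progression has step at most $E$, length at least $T/E$, and lies in $[-ET,ET]$. Expanding in the variable $n$ and clearing denominators, we find a positive integer $r_0\leqslant E$ such that, for $l\geqslant1$, the coefficient of $n^l$ in
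$$r_0\big(\chi_i(g(n))+m_i\theta(n)\big)$$
is within $E/T^l$ of an integer.

The coefficients of $r_0\chi_i\circ g$ have size at most $E\eta<1/2$. If some $m_i\neq0$, then (1) follows with $r=r_0|m_i|$. Otherwise the nearest integers are all zero, so the coefficient of $n^l$ in $\chi_i\circ g$ is at most $E/T^l$ in absolute value. In this case $\xi$ vanishes on $G'_{(s)}$, where $G'=\bigcap_i\ker\chi_i$.

Pass to a maximal linearly independent subfamily of the $\chi_i$. Choose $Z_j$ in the Lie algebra, of size at most $E$, with $\chi_i(\exp Z_j)=1_{i=j}$. Set
$$g_0(n)=\exp\Big(\sum_i\chi_i(g(n))Z_i\Big),\qquad g'(n)=g_0(n)^{-1}g(n).$$
Then $g'$ takes values in $G'$. By the Baker--Campbell--Hausdorff formula, $\log g'$ is a polynomial of bounded degree with zero constant term and coefficients at most $E\eta$. On $I$, the coordinates of $g_0$ are at most $E$ and change by at most $E/T$ at each step. By the pigeonhole principle, there are an interval $I'\subset I$ of length at least $T/E$ and $n_0\in I'$ such that $F(g_0(n_0)g'(n)\Gamma)$ has correlation at least $1/E$ on $I'$ with $e(\theta)$ or $\zeta$ respectively.

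The restriction of $F(g_0(n_0)\,\cdot)$ to $G'/(G'\cap\Gamma)$ is invariant under $G'_{(s)}$. So this is an $(L^{O(1)},E\eta)$-sequence on the group $G'/G'_{(s)}$, whose step is less than $s$. The induction hypothesis finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{base}}
Write the elements of $Y$ as $y=y_1+Qn$ with $0\leqslant y_1<Q$. Then $n$ ranges over an interval $I_0\subset[-2M/\tau,2M/\tau]$ of length $M$.

\begin{lemma}\label{reduction}
Let $f_1,\dots,f_t$ be $(Q,M^{-\varepsilon})$-slow. Let $w_x(y)$ be a sum of at most two functions of the form $f(x)e(\theta_x(y))$, with $f$ being $1$-bounded and $\theta$ a twist. Suppose that
$$\Big|\EE_x\EE_{y\in Y}w_x(y)\prod_{j=1}^tf_j(x+P_j(y))\Big|\geqslant\tau/4.$$
Then, with $L=\log^{O(1)}(1/\tau)$, there are an integer $x$, an interval $I\subset I_0$ of length at least $e^{-L}M$, and an $(L,M^{-\varepsilon/4})$-sequence $\psi$ such that
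$$|\EE_{n\in I}w_x(y_1+Qn)\psi(n)|\geqslant e^{-L}.$$
\end{lemma}
\begin{proof}
Let $H=\lfloor M^{\varepsilon/2}\rfloor$, and let $\B$ be the partition of $\ZZ$ according to $z\bmod Q$ and $\lfloor z/(QH)\rfloor$. With an error $O(M^{-\varepsilon/2})$, we may assume that $f_1,\dots,f_t$ are $\B$-measurable. We replace them one at a time using dual functions, a device known as stashing \cite{Man}.

Suppose that $f_1,\dots,f_{j-1}$ have been replaced by other $1$-bounded functions, and that the average has size at least $\sigma=\exp(-\log^{O(1)}(1/\tau))$. Write it as $\EE f_j\D$, where $|\D|\leqslant2$, and put $b=\frac12\EE(\overline\D\mid\B)$. Then $\EE b\D\geqslant\sigma^2/2$. Lemma \ref{control}, applied to one of the two summands of $w$, gives $[b]_{(D[T])^s}\geqslant\sigma^{O(1)}$ with $DT\geqslant\sigma^{O(1)}(QM)^{\deg P_j}$.

Since $b$ is $\B$-measurable, $\EE_z|b(z+Qn)-b(z)|\leqslant2|n|/H$. We can therefore replace $D[T]$ by $Q[DT/Q]$ with an error $O(D/H)$. By \eqref{monotone},
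$$[b]_{(QH[T'])^s}\geqslant\sigma^{O(1)}\quad\text{for some $T'$ with}\quad QHT'\geqslant\sigma^{O(1)}(QM)^{\deg P_j}.$$
Put $b_u(n)=b(u+QHn)$ for $0\leqslant u<Q$. The left-hand side equals
$$\EE_u\EE_n\EE_{h^0,h^1\in[T']^s}\prod_\omega\C^{|\omega|}b_u(n+h_1^{\omega_1}+\dots+h_s^{\omega_s})\ll\EE_u\EE_n\|b_u(n+\cdot)\|_{U^s[sT']}^{2^s}.$$
For the inequality, restrict $b_u(n+\cdot)$ to $[sT']$, embed it in a cyclic group of order $O(T')$, and extend the range of each pair $h_i^0,h_i^1$ in turn to the whole group. This only increases the sum, because $s\geqslant2$.

Hence there is a partition of $\ZZ$ into intervals $J$ of length $sT'$ such that $\|b_u\|_{U^s(J)}\geqslant\sigma^{O(1)}$ for a proportion $\sigma^{O(1)}$ of the pairs $(u,J)$. For each such pair, Lemma \ref{LSS} gives a nilsequence $\phi_{u,J}$ of size at most $\log^{O(1)}(1/\tau)$. We normalise it so that its correlation with $\overline{b_u}$ on $J$ is positive. Put $\phi_{u,J}=0$ for the other pairs, and define
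$$\phi(z)=\phi_{u,J}(\lfloor z/(QH)\rfloor)\qquad\text{when }z\equiv u\bmod Q\text{ and }\lfloor z/(QH)\rfloor\in J.$$
This function is $\B$-measurable, so
$$\EE\phi\D=2\,\EE\phi\overline b\geqslant\sigma'=\exp(-\log^{O(1)}(1/\tau)).$$
Let $\varphi:[0,1]\to[0,1]$ be $O(1/\sigma')$-Lipschitz, vanish at $0$ and $1$, and equal $1$ on $[\sigma'/100,1-\sigma'/100]$. We replace $f_j$ by $\phi(z)\varphi(\{z/(QH)\})$. The average still has size at least $\sigma'/2$.

After $t$ replacements, the average has size at least $e^{-L_1}$, where $L_1=\log^{O(1)}(1/\tau)$. On each residue class modulo $Q$, the $j$-th function is given by a single pair $(u,J)$ on intervals of length at least $e^{-L_1}(QM)^{\deg P_j}$. Split $I_0$ into intervals of length comparable to $\tau^de^{-3L_1}M$, and choose one, $I$, on which the average is no smaller. For $n\in I$, the number $P_j(y_1+Qn)$ is constant modulo $Q$ and varies by $O(e^{-3L_1}(QM)^{\deg P_j})$. So outside a set of $x$ of density $O(e^{-2L_1})$, the pair $(u,J)$ attached to $x+P_j(y_1+Qn)$ does not depend on $n\in I$, for any $j$.

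Choose such an $x$ for which the average over $n\in I$ has size at least $e^{-L_1}/2$. Apply Lemma \ref{flow} to each factor, with $p(n)=(x+P_j(y_1+Qn))/(QH)$. The nonconstant coefficients of $p$ are $O(Q^d/H)$. By \eqref{standing}, the product of the $t$ factors is an $(L,M^{-\varepsilon/4})$-sequence.
\end{proof}

Lemmas \ref{small} and \ref{reduction} have quasipolynomial losses. We use them only to bound error terms; the polynomial bound on the modulus comes from a complete exponential sum.

\begin{proof}[Proof of Lemma \ref{base}]
Let $R=\exp(\log^C(1/\tau))$. Call $x$ \emph{major} if
$$\theta_x(y_1+Qn)=\theta_x(y_1)+\rho_x(n)+\kappa_x(n),$$
where $\rho_x,\kappa_x$ are polynomials of degree at most $d$ with zero constant term, the coefficients of $\rho_x$ are rational with a common denominator at most $R$, and those of $\kappa_x$ have size at most $M^{-\varepsilon/5}$. Apply Lemma \ref{reduction} and Lemma \ref{small}(1) with
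$$w_x(y)=1_{x\text{ not major}}\,f_0(x)e(\theta_x(y)).$$
If $C$ is large enough, they show that the $x$ which are not major contribute less than $\tau/4$ to $\Lambda_Y^\theta(f_0,\dots,f_t)$.

For major $x$, let $S_x$ be the mean of the periodic sequence $e(\rho_x(n))$, and consider
$$w_x(y_1+Qn)=1_{x\text{ major}}\,f_0(x)e(\theta_x(y_1)+\kappa_x(n))\big(e(\rho_x(n))-S_x\big).$$
This weight also contributes less than $\tau/4$. Otherwise, by Lemma \ref{reduction}, some sequence $e(\rho_x)-S_x$ would correlate with $e(\kappa_x)\psi$. The former has mean zero and period at most $R$, and the latter is a $(\log^{O(1)}(1/\tau),M^{-\varepsilon/5})$-sequence. This contradicts Lemma \ref{small}(2).

What remains of $\Lambda_Y^\theta(f_0,\dots,f_t)$ has size at least $\tau/2$. Hence $|S_x|\geqslant\tau/2$ for some major $x$ with $f_0(x)\neq0$. If $r$ is the least common denominator of the coefficients of $\rho_x$, then the standard bound for complete exponential sums gives $|S_x|\ll r^{-c}$. Thus $r\leqslant\tau^{-O(1)}$. Substituting $n=(y-y_1)/Q$, we see that the nonconstant coefficients of $rQ^d\theta_x(y)$ are within $O(rQ^dM^{-\varepsilon/5})$ of integers. This is at most $M^{-\varepsilon/6}$.
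\end{proof}

\section{Lower bounds for sets lacking the progression \eqref{example}}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\gamma=1/\lceil\log_2(t+1)\rceil$, and let $Y$ be at least a large constant $Y_0$. Put $T=\lfloor Y^{2t}/10\rfloor$ and $m=\lceil100tY^t\rceil$. By Rankin's construction \cite{Ran}, there is $S\subset[m]$ of density at least $\exp(-C(\log Y)^\gamma)$ with no arithmetic progression of length $t+1$. Let $A_Y$ be the periodic set of integers $x$ such that $x/T$ is within $1/10$ of $S+2m\ZZ$. Its density is also at least $\exp(-C(\log Y)^\gamma)$.

Suppose that $A_Y$ contains \eqref{example} with $Y\leqslant|y|<Y^{3/2}$. Divide the $j$-th term by $T$, and let $n_j$ be the nearest integer. Since $|y|^t/T\leqslant1/100$, we have $|n_j-(x+jy^{2t})/T|<1/8$. The second differences of the integers $n_j$ therefore vanish. Their common difference lies between $9$ and $20Y^t+1$, so they form a nontrivial progression in a single translate of $S$. This is impossible.

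Now take $Y_i=Y_0^{(3/2)^i}$ for all $i\geqslant0$ with $Y_i\leqslant N$. Intersect $[N]$ with independent random translates of the sets $A_{Y_i}$, and with a random residue class modulo a constant larger than all $|jy^{2t}+y^j|$ with $|y|<Y_0$. The intersection lacks \eqref{example}. Its expected size is
$$\gg N\exp\Big(-C\sum_i(\log Y_i)^\gamma\Big)\geqslant N\exp(-C'(\log N)^\gamma).\qedhere$$
\end{proof}

\section{Further discussion}
Our argument gives no useful dependence on $K$ in Theorem \ref{main}, because Lemma \ref{dense} uses the Bergelson--Leibman theorem qualitatively. It seems reasonable to expect a bound $N\exp(-(\log N)^c)$ for each separated family. By Theorem \ref{lower}, the exponent $c$ would have to depend on the family.

Theorem \ref{main} also applies when the family becomes separated after another term of the progression is taken as the base point. Choosing the base point in a pair of terms whose difference has the least degree, we see that this covers every linearly independent pair $P_1,P_2$. It does not cover all longer independent families. An example which we cannot treat is
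$$x,\ x+y,\ x+y^3,\ x+y^3+y^2.$$
Here \eqref{degrees} fails for every base point, and in Step 2 of the proof of Lemma \ref{lowering} the block containing $x+P_m(y)$ need not be determined by $x$.

Linearly dependent progressions such as $x,x+y^2,x+2y^2$ or $x,x+y,x+2y,x+y^2$ also lie outside our method, as Theorem \ref{inverse} is false for them. Extending Theorem \ref{erdos} to all polynomial progressions along these lines would require a version of Theorem \ref{counting} in which level sets of nilsequences take the place of residue classes.

\end{document}
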